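\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\slN}{\mathfrak{sl}_N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\dep}{depth}

\begin{document}
\title{On the Length of the Lee Spectral Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

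\begin{abstract}
Lee defined a spectral sequence that starts at the rational Khovanov homology of a knot. Manolescu and Marengon found a knot for which its second differential is nonzero, and asked about the later ones. We prove that every differential is nonzero for some knot. The same holds for the Bar-Natan spectral sequence over every field and for Gornik's $\slN$ spectral sequence for every $N\ge2$. In each case, the greatest length attained by a knot with at most $c$ crossings grows like $\sqrt c$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Lee}, Lee deforms the Khovanov complex of a knot. The result is a spectral sequence from rational Khovanov homology to a two-dimensional vector space, whose differential $d_k$ changes the quantum grading by $4k$. Its last page carries Rasmussen's invariant \cite{Ras}. There are analogues due to Bar-Natan and Turner \cite{BN05,Tur}, which can be defined over any field, and to Gornik \cite{Gor}, for $\slN$ homology.

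For many years $d_1$ was the only differential ever observed in Lee's spectral sequence. Collapse after $d_1$ would imply the Knight Move Conjecture \cite{BN02}, and the same collapse was conjectured for every $N$; see \cite[Section 2]{Lew}. Manolescu and Marengon \cite{MM} disproved the Knight Move Conjecture with a knot for which $d_2\neq0$, and asked whether each $d_k$ with $k\ge3$ can also be nonzero. Our main result answers this question, and disproves the collapse conjecture for every $N$.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is a knot for which $d_1,\dots,d_k$ are all nonzero in the Lee spectral sequence over $\Q$, in the reduced Bar-Natan spectral sequence over every field, and in the Gornik spectral sequence for every $N\ge2$. The knot can be chosen to be ribbon.
\end{theorem}

All of these spectral sequences come from the equivariant $\slN$ complex. Its homology $H^*(K)$ is a module over the algebra $A$ of the unknot. Let $\omega\in A$ be the derivative of the polynomial that defines $A$; see Section~\ref{sec:complex}. We deduce Theorem~\ref{thm:main} from the following statement, which for $N=2$ holds over $\Z$.

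\begin{theorem}\label{thm:summands}
Let $\ell_1,\dots,\ell_r$ be positive integers. There is a knot $K$ with at most $900\sum_i\ell_i^2$ crossings such that, for every $N\ge2$, the $A$-module $H^0(K)$ has a direct summand $\bigoplus_i A/(\omega^{\ell_i})$.
\end{theorem}

A quadratic number of crossings is also necessary. Call the largest $k$ with $d_k\ne0$ the \emph{length} of a spectral sequence.

\begin{theorem}\label{thm:growth}
Fix any one of the spectral sequences in Theorem~\ref{thm:main}, and let $\lambda(c)$ be its greatest length among knots with at most $c$ crossings. Then
\[
\lfloor \sqrt c/60\rfloor\le\lambda(c)\le 62\sqrt c\,.
\]
\end{theorem}

These lengths give lower bounds for the unknotting number \cite{Ali,AD} and for the ribbon distance \cite{Sar}. By Theorem~\ref{thm:main}, the bounds can be arbitrarily large on knots whose Rasmussen invariant is zero. Two related quantities were already known to be unbounded. One is the torsion order in knot Floer homology \cite{JMZ}. The other is the invariant of Iltgen, Lewark, and Marino \cite{ILM}, which comes from the integral Bar-Natan complex and can exceed the torsion order. To our knowledge, the lengths in Lee's and Gornik's spectral sequences were not known to be unbounded on knots for any fixed $N$.

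One step of our method parallels the proof by Tripp and Winkeler \cite{TW} that the higher pages of Dowlin's spectral sequence are invariants. They control all the higher pages at once by cancelling summands in the complex of a small tangle, following Bar-Natan \cite{BN07}. For the tangle in a Reidemeister III move, the simplified complex has \emph{two} crossingless terms in an extreme homological degree \cite[Section 5.2]{TW}. We use this tangle as a switch with two positions. For a knot built from such switches, the top homology records how the sublevel sets of a function on the cube of positions merge with each other. Two minima separated by a high barrier then give a long differential.

Several questions remain. One is whether the lower homological degrees of these knots see the higher homology of the sublevel sets. Another is whether similar diagrams give long differentials in Dowlin's spectral sequence.

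\subsection*{Organization}
Section~\ref{sec:ss} recalls the spectral sequences and introduces the diagrams we use, which are encoded by ``switch graphs''. Section~\ref{sec:top} computes their top homology. Section~\ref{sec:moves} describes three operations on switch graphs. In Section~\ref{sec:length} we construct graphs with a high barrier and prove the three theorems. Two algebraic lemmas are in Appendix~\ref{sec:algebra}.

\subsection*{Conventions}
\begin{itemize}
\item Differentials raise the homological degree by $1$. The shift $\{j\}$ raises the quantum degree by $j$. We omit quantum shifts when they play no role.
\item Dots have quantum degree $2$, as in \cite{KR}. For $N=2$ this reverses Khovanov's quantum grading.
\item Links are oriented, and band moves respect orientations.
\item Plane graphs are finite. They may be disconnected and may have multiple edges.
\item A spectral sequence with no nonzero differential has length $0$.
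\end{itemize}

\section{The Spectral Sequences}\label{sec:ss}

This section lists the facts about link homology that we use, and relates the spectral sequences to torsion. It then defines the diagrams that will supply our examples.

\subsection{The equivariant complex}\label{sec:complex}

Fix $N\ge2$. Let $\kk=\Z$ if $N=2$, and let $\kk=\CC$ if $N\ge3$. Set
\[
R=\kk[\alpha_0,\dots,\alpha_{N-1}],\qquad f(x)=x^N+\alpha_{N-1}x^{N-1}+\dots+\alpha_0,\qquad A=R[x]/(f(x)).
\]
These rings are graded so that $\deg x=2$ and $f$ is homogeneous. Write
\[
\delta(x,y)=\frac{f(x)-f(y)}{x-y},\qquad \omega=\delta(x,x)=f'(x).
\]
Eliminating $\alpha_0$ identifies $A$ with the polynomial ring $\kk[\alpha_1,\dots,\alpha_{N-1},x]$. The element $\omega$ has degree $2(N-1)$. It is prime, because it is monic and linear in $\alpha_1$.

Let $C(D)$ be the equivariant $\slN$ complex of a link diagram $D$, with homology $H^*(D)$. For $N=2$ we use the complex of \cite{BN05,Kho}. For $N\ge3$ we use Krasner's equivariant version \cite{Kra} of the Khovanov--Rozansky complex \cite{KR}. The following standard properties come from these sources; see also \cite[Section 2]{LL}. Formulas for maps hold up to units of $\kk$.

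\begin{enumerate}
\item[(C1)] \emph{Locality.} The complex is defined for tangle diagrams, and gluing tangles corresponds to tensor product. Let $O$ be the oriented smoothing of a crossing, and let $\Theta$ be its other resolution, suitably shifted. A negative crossing has complex $\Theta\to O\{N-1\}$ in degrees $-1,0$. A positive crossing has complex $O\{1-N\}\to\Theta$ in degrees $0,1$. Reidemeister moves induce homotopy equivalences of tangle complexes.

\item[(C2)] \emph{Dots.} A point $p$ on an edge of $D$ gives a chain endomorphism $x_p$ with $f(x_p)=0$. These operators commute with each other, and $x_p$ commutes with maps and homotopies supported in a disk that misses $p$. If $p$ and $q$ are on the same link component, then $x_p$ and $x_q$ are homotopic, by a sum of homotopies supported at crossings.

\item[(C3)] \emph{Circles.} A crossingless diagram with $r$ circles has complex $A^{\otimes r}\{r(1-N)\}$, where the tensor product is over $R$. A dot on the $i$th circle acts by the variable $x_i$ of the $i$th factor. Now suppose these are the Seifert circles of a diagram, and change $O$ to $\Theta$ at one crossing between circles $i$ and $j$. The new module is a shift of $A^{\otimes r}/(\delta(x_i,x_j))$. The map $O\to\Theta$ is the quotient map, and $\Theta\to O$ is multiplication by $x_i-x_j$.

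\item[(C4)] \emph{Saddles.} An oriented saddle between two arcs induces a local chain map. Following it by the reverse saddle gives $\delta(x_p,x_q)$, where $p$ and $q$ lie on the two arcs.

\item[(C5)] \emph{Connected sums.} The dot at a basepoint makes $C(D)$ a bounded complex of finitely generated free $A$-modules. Its homotopy type is an invariant of the pointed link, and $C(K\#K')\simeq C(K)\otimes_AC(K')$.
\end{enumerate}

For $N=2$, these formulas use the following convention. Color the regions of $D$ as a checkerboard. If the region to the left of $p$ is black, then $x_p$ is the usual dot $X_p$. Otherwise it is the conjugate $-\alpha_1-X_p$.

The next lemma is a form of the canonical generators of Lee and Gornik. Suppose that $D$ has $r$ Seifert circles. Define $\eps\colon C^0(D)\to A$ by projecting to the oriented resolution and then setting every $x_i$ equal to $x$. Let
\[
g=\prod_{i=2}^r\delta(x_1,x_i),
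\]
regarded as an element of the oriented resolution.

\begin{lemma}\label{lem:canonical}
The map $\eps$ vanishes on boundaries, and $\eps\circ x_p=x\eps$ for every $p$. The element $g$ is a cycle, and $\eps(g)=\omega^{r-1}$.
\end{lemma}

\begin{proof}
By (C3), each component of the differential that enters the oriented resolution has image in some ideal $(x_i-x_j)$, which $\eps$ kills. The formulas for $\eps\circ x_p$ and $\eps(g)$ follow from the definitions.

Since $(x_i-x_1)\delta(x_1,x_i)=0$, every difference $x_i-x_j$ annihilates $g$. Write $A^{\otimes r}$ as $A^{\otimes(r-1)}[x_j]$ modulo $(x_j-x_i)\delta(x_i,x_j)$. This shows that the annihilator of $x_i-x_j$ is generated by $\delta(x_i,x_j)$. Thus every quotient map in (C3) kills $g$.
\end{proof}

\subsection{Differentials and torsion}\label{sec:torsion}

Each spectral sequence is determined by a ring map $A\to S$ and an element $t\in S$.

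\begin{itemize}
\item For Gornik's, take $S=\F[x]$ with $\F=\CC$, send $\alpha_1,\dots,\alpha_{N-1}$ to $0$, and put $t=x^N$. Lee's is the case $N=2$, with $\F=\Q$.
\item For the reduced Bar-Natan spectral sequence over a field $\F$, take $N=2$ and $S=\F[h]$. Send $x\mapsto0$ and $\alpha_1\mapsto-h$, and put $t=h$.
\end{itemize}

Let $C(K;S)=C(K)\otimes_AS$, with homology $H^*(K;S)$. This is a graded complex of free $\F[t]$-modules. Setting $t=1$ gives the filtered complex that defines the spectral sequence. We write $d_k$ for the differential that changes the quantum degree by $k\deg t$. By Lemma~\ref{lem:pages},
\begin{equation}\label{eq:pages}
d_k\ne0\iff \F[t]/(t^k)\text{ is a direct summand of the $\F[t]$-module }H^*(K;S).
\end{equation}

Let $\Ord(K)$ be the least $e\ge0$ such that $\omega^e$ annihilates the torsion submodule of $H^*(K;S)$. In each case above, $\omega$ divides $t$ and $t$ divides $\omega^2$ in $S$. The length $\lambda(K)$ of the spectral sequence therefore satisfies
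\begin{equation}\label{eq:ord}
\tfrac12\Ord(K)\le\lambda(K)\le\Ord(K).
\end{equation}

\subsection{Diagrams associated to a switch graph}\label{sec:graphs}

\begin{definition}
A \emph{switch graph} is a nonempty plane bipartite graph $G$ whose two classes of vertices are called \emph{nodes} and \emph{switches}. Every switch has valence three. One of its edges, the \emph{stem}, is labeled $+$. The other two, the \emph{branches}, are labeled $-$.
\end{definition}

We write $V$ for the set of nodes and $Y$ for the set of switches. The link diagram $D(G)$ is defined as follows. Thicken the vertices to disjoint disks. Orient their boundaries counterclockwise for nodes and clockwise for switches. Then replace each edge by a half-twisted band whose crossing has the sign of that edge, and take the boundary of the resulting surface. The Seifert circles of $D(G)$ are the boundaries of the disks.

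Near each switch, the three crossings form a tangle with six endpoints, the \emph{switch tangle}. It is one side of a Reidemeister III move, or equivalently a triple crossing in the sense of Adams \cite{Ada}. The rest of $D(G)$ consists of \emph{node arcs}, which run along the boundaries of the node disks. The circle around an isolated node counts as one node arc.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9,thick]
\foreach \s in {0,4.5,8.5}{
  \fill (\s,-1.1) circle (3pt);
  \fill (\s-1,0.8) circle (3pt);
  \fill (\s+1,0.8) circle (3pt);}
\draw (0,0)--(0,-1.1) node[midway,right]{$+$};
\draw (0,0)--(-1,0.8) node[midway,below left]{$-$};
\draw (0,0)--(1,0.8) node[midway,below right]{$-$};
\draw[fill=white] (0,0) circle (3.5pt);
\draw (4.5,-1.1) .. controls (4.5,0) .. (3.5,0.8);
\draw (8.5,-1.1) .. controls (8.5,0) .. (9.5,0.8);
\end{tikzpicture}
\caption{A switch and its two positions. The three nodes need not be distinct.}
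\label{fig:switch}
\end{figure}

A \emph{state} $a$ is a choice of one branch at every switch. It determines a plane graph $G_a$ with vertex set $V$ and one edge for each switch, formed by the stem and the chosen branch; see Figure~\ref{fig:switch}. Let $\kappa(a)$ be the number of components of $G_a$, and let
\[
\rho(a)=|V|-\kappa(a).
\]
Two states are \emph{adjacent} if they differ at exactly one switch. This makes the set of states into a cube graph $Q$. Let $Q_j$ be the subgraph spanned by the states with $\rho\le j$.

\begin{definition}\label{def:P}
The $\Z[T]$-module $P(G)$ has a generator $[a]$ for each state $a$, and a relation
\[
[b]=T^{\rho(b)-\rho(a)}[a]
\]
whenever $a$ and $b$ are adjacent and $\rho(b)\ge\rho(a)$. The \emph{depth} of $G$ is the least $\ell\ge0$ such that, for every $j$, any two states in $Q_j$ are joined by a path in $Q_{j+\ell}$.
\end{definition}

By Lemma~\ref{lem:elder}, a switch graph of depth $\ell>0$ has $\Z[T]/(T^\ell)$ as a direct summand of $P(G)$.

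\section{The Top Homology}\label{sec:top}

The diagram $D(G)$ has $|Y|$ positive crossings, so its complex extends up to homological degree $|Y|$. We show that everything above degree $0$ cancels, and that degree $0$ is described by $P(G)$.

\begin{theorem}\label{thm:top}
Let $G$ be a switch graph such that $D(G)$ represents a knot $K$. Then $H^i(K)=0$ for $i>0$, and
\[
H^0(K)\cong P(G)\otimes_{\Z[T]}A,
\]
where $T$ acts on $A$ by $\omega$. Moreover, $H^0(K;S)\cong H^0(K)\otimes_AS$.
\end{theorem}

We begin with a single switch. Number its branches $1$ and $2$, and let $Z$ be the complex of the switch tangle. By (C1), the oriented smoothing of a negative crossing gives a subcomplex. Let $X_i\subset Z$ be the subcomplex in which we keep branch $i$ and smooth the other branch.

In the tangle for $X_i$, the switch disk is a bigon whose two crossings have opposite signs. A Reidemeister II move removes them. It leaves a crossingless tangle $E_i$, in which an untwisted band runs along the stem and branch $i$. Thus $X_i\simeq E_i\{N-1\}$, in homological degree $0$.

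\begin{lemma}\label{lem:local}
The complex $Z$ is homotopy equivalent to a complex $Z'$ supported in degrees $-2,-1,0$, with $(Z')^0=(E_1\oplus E_2)\{N-1\}$. Under this equivalence, the inclusion of $E_i\{N-1\}$ corresponds up to homotopy to the inclusion of $X_i$.
\end{lemma}

\begin{proof}
Let $X_0\subset Z$ be the subcomplex in which both branches are smoothed. Its remaining crossing is a kink. By Reidemeister I, $X_0$ is homotopy equivalent to a single term in degree $0$.

Let $X\subset Z$ be the subcomplex in which at least one branch is smoothed. There are termwise split exact sequences
\[
0\to X_0\to X_1\oplus X_2\to X\to0,\qquad 0\to X\to Z\to Z/X\to0.
\]
In $Z/X$ both branches have the resolution $\Theta$, so this complex lies in degrees $-2$ and $-1$.

Let $\iota\colon X_1\oplus X_2\to Z$ be the sum of the inclusions. By the octahedral axiom, $\cone(\iota)$ is an extension of $X_0[1]$ and $Z/X$ in the homotopy category. It is therefore equivalent to a complex $W$ in degrees $-2$ and $-1$. Rotating the triangle of $\iota$ gives
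\[
Z\simeq\cone\bigl(W[-1]\to X_1\oplus X_2\bigr)\simeq\cone\bigl(W[-1]\to(E_1\oplus E_2)\{N-1\}\bigr).
\]
We take the last complex as $Z'$.
\end{proof}

\begin{remark}
For $N=2$, the complex $Z'$ has one, two, and two crossingless terms in degrees $-2$, $-1$, and $0$. This is the mirror of the five-term complex in \cite[Section 5.2]{TW}. For larger $N$ the lower terms contain webs, but we will not need to know what they are.
\end{remark}

For a state $a$, let $D_a$ be the crossingless diagram obtained by putting the chosen tangle $E_i$ at every switch. It is the boundary of a regular neighborhood of $G_a$. By Euler's formula, its number of circles is
\begin{equation}\label{eq:circles}
|D_a|=2\kappa(a)-|V|+|Y|.
\end{equation}
For an edge $e=\{a,b\}$ of $Q$, let $D_e$ be the diagram that keeps the switch tangle where $a$ and $b$ differ, and agrees with $D_a$ elsewhere.

Mark a point on each node arc. Then every component of $D(G)$, $D_a$, or $D_e$ contains a marked point. If the dots at these points act on a module $M$, let $\overline M$ be its quotient by all the differences $x_p-x_q$. This is an $A$-module, and $M\mapsto\overline M$ is right exact. By (C3), $\overline{C(D_a)}\cong A$.

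\begin{lemma}\label{lem:edge}
For each edge $e$ of $Q$, we have $\overline{H^0(D_e)}\cong A$.
\end{lemma}

\begin{proof}
The three crossings of $D_e$ join the circle of the switch to three other Seifert circles, which need not be distinct. A circle that meets only one crossing forms a kink. If all three are distinct, then $D_e$ represents an unlink. Otherwise, apart from kinks and crossingless circles, $D_e$ is the closure of one of the $2$-braids $\sigma\sigma^{-1}$, $\sigma^{-2}$, or $\sigma\sigma^{-2}$.

In every case the link has a diagram with no positive crossings. By (C1) and (C2), we may use that diagram to compute $\overline{H^0(D_e)}$. By (C3), its homology in degree $0$ is the quotient of $A^{\otimes r}$ by some of the differences $x_i-x_j$. Dividing by all the differences leaves $A$.
\end{proof}

We can now assemble the switches.

\begin{proof}[Proof of Theorem~\ref{thm:top}]
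Replace $Z$ by $Z'$ at every switch. This gives a complex $C'$ supported in degrees at most $0$, and a homotopy equivalence $C'\simeq C(D(G))$ that commutes with the marked dots. Hence $H^i(K)=0$ for $i>0$, and $H^0(K)$ is the cokernel of $(C')^{-1}\to(C')^0$. Cokernels commute with $-\otimes_AS$, which proves the last assertion.

The module $(C')^0$ is the sum of the modules $C(D_a)\{(N-1)|Y|\}$ over all states. The module $(C')^{-1}$ has one summand for each edge $e=\{a,b\}$ of $Q$. This summand maps into $C(D_a)\oplus C(D_b)$, and the cokernel of that map is $H^0(D_e)$, by Lemma~\ref{lem:local} applied to $D_e$.

Since $K$ is a knot, (C2) gives $H^0(K)=\overline{H^0(K)}$. Let $z_a$ denote the generator $1$ of $C(D_a)$. Right exactness gives a presentation
\begin{equation}\label{eq:presentation}
H^0(K)\cong\Bigl(\bigoplus_aAz_a\Bigr)\Big/\sum_eM_e,\qquad M_{\{a,b\}}\subset Az_a\oplus Az_b,
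\end{equation}
where $(Az_a\oplus Az_b)/M_{\{a,b\}}\cong A$ by Lemma~\ref{lem:edge}. We will determine $M_e$ using the map $\eps\colon H^0(K)\to A$ from Lemma~\ref{lem:canonical}.

First we compute $\eps(z_a)$. Take the chosen subcomplex $X_i$ at every switch. The resulting subcomplex of $C(D(G))$ contains the oriented resolution, and so it contains the cycle $g$. Its homology is $C(D_a)$, which is generated by $z_a$ under the action of $R$ and the dots. It follows that $\eps(z_a)$ divides $\eps(g)$, which is a power of the prime $\omega$. After multiplying $z_a$ by a unit of $\kk$, we may assume that $\eps(z_a)$ is a power of $\omega$.

The exponent is fixed by the quantum grading. The oriented resolution of $D(G)$ has $|V|+|Y|$ circles, and each switch shifts it by $N-1$. Its generator $1$, which $\eps$ sends to $1$, therefore has degree $-(N-1)|V|$. By \eqref{eq:circles},
\[
\deg z_a=(N-1)(|Y|-|D_a|)=(N-1)(|V|-2\kappa(a)).
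\]
The difference between these degrees is $2(N-1)\rho(a)$. Hence
\[
\eps(z_a)=\omega^{\rho(a)}.
\]

Now let $e=\{a,b\}$, with $\rho(b)\ge\rho(a)$. The map $\eps$ kills $M_e$, so it induces a nonzero $A$-linear map
\[
A\cong(Az_a\oplus Az_b)/M_e\longrightarrow A.
\]
Since $A$ is a domain, this map is injective. Thus $M_e$ is the entire kernel of $\eps$ on $Az_a\oplus Az_b$. That kernel is generated by $z_b-\omega^{\rho(b)-\rho(a)}z_a$. So \eqref{eq:presentation} is the presentation in Definition~\ref{def:P}, with $T$ replaced by $\omega$.
\end{proof}

\begin{remark}
One can picture $z_a$ as a surface bounded by $K$, and multiplication by $\omega$ as adding a tube. The presentation then resembles the Bar-Natan skein modules of Asaeda and Frohman \cite{AF}. Those modules, together with Rozansky's homology for links in $S^2\times S^1$ \cite{Roz}, motivated our construction. The proofs do not use them.
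\end{remark}

\section{Graph Moves}\label{sec:moves}

In this section we give three operations on switch graphs. They let us prescribe the depth exactly, combine several examples, and turn a link into a knot.

\subsection{Deletion}

To \emph{delete} a switch is to remove it together with its three edges.

\begin{proposition}\label{prop:deletion}
If $0\le\ell\le\dep(G)$, then some graph obtained from $G$ by deleting switches has depth exactly $\ell$.
\end{proposition}

\begin{proof}
A graph with no switches has depth $0$. It therefore suffices to show that $\dep(G)\le\dep(G')+1$ when $G'$ is obtained by deleting one switch.

Write the states of $G$ as pairs $(a,i)$, where $a$ is a state of $G'$ and $i$ is the position of that switch. Adding an edge to a graph lowers the number of components by $0$ or $1$, so
\[
\rho'(a)\le\rho(a,i)\le\rho'(a)+1.
\]
Suppose $(a,i)$ and $(b,i')$ both have $\rho\le j$. Then $a$ and $b$ are joined by a path on which $\rho'\le j+\dep(G')$. Follow this path with $i$ fixed, and then change $i$ to $i'$ if necessary. Along the resulting path, $\rho\le j+\dep(G')+1$.
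\end{proof}

\subsection{Disjoint union}

\begin{proposition}\label{prop:union}
We have $P(G\sqcup G')\cong P(G)\otimes_{\Z[T]}P(G')$. In particular, the direct sum of the torsion submodules of $P(G)$ and $P(G')$ is a direct summand of $P(G\sqcup G')$.
\end{proposition}

\begin{proof}
A state of $G\sqcup G'$ is a pair of states, and $\rho$ is additive. The two sides thus have the same presentation. By Lemma~\ref{lem:elder}, each factor is the direct sum of $\Z[T]$ and its torsion submodule, which gives the second statement.
\end{proof}

\subsection{Clasps}

Choose two node arcs that border the same face of $G$. To \emph{add a clasp}, place a new switch in that face, attach its branches at the two arcs, and attach its stem to a new node of valence one.

\begin{proposition}\label{prop:clasp}
Adding a clasp does not change $P(G)$. If $D(G)$ has $\mu$ components, then one can add $\mu-1$ clasps so that the diagram represents a knot.
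\end{proposition}

\begin{proof}
In either position, the new switch attaches a leaf to $G_a$. Hence $\rho(a,1)=\rho(a,2)=\rho(a)+1$. The relations in the new direction of the cube identify $[a,1]$ with $[a,2]$, and the remaining relations are those of $P(G)$.

Up to a kink, adding a clasp attaches a band with one full twist to the surface bounded by $D(G)$. If the two node arcs are on different link components, it merges those components. We must show that two such arcs can be found in a common face whenever $\mu>1$.

Suppose not. Then we can label each face of $G$ by the single link component that contains all its node arcs. Consider the three corners at a switch. The strand that runs along the switch disk in one corner crosses a half-twisted band at each end. It therefore joins node arcs in the faces at the other two corners. So the faces at all three corners have the same label. Every edge of $G$ meets a switch, so any two faces sharing an edge have the same label. The dual graph is connected, and hence all labels agree. Since every link component contains a node arc, $\mu=1$.
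\end{proof}

\section{Length}\label{sec:length}

We now construct switch graphs of large depth and deduce Theorems~\ref{thm:main} and~\ref{thm:summands}. We finish with the upper bound in Theorem~\ref{thm:growth}.

\subsection{The grid}

Let $m\ge2$, and let $\Gamma$ be the square grid graph on $\{1,\dots,2m\}^2$. Call a vertex \emph{even} or \emph{odd} according to the sum of its coordinates. Draw a circle of radius $1/2$ around each vertex. Orient it counterclockwise if the vertex is even, and clockwise if it is odd.

Neighboring circles are tangent at the midpoints of the edges of $\Gamma$. Put a node at each such midpoint. The two circles through a node run in the same direction there, so we can merge short initial segments of the two outgoing arcs without creating a crossing. Make the merged segment a stem, and put a switch at its far end. The remaining parts of the two arcs, which end at the next nodes on their circles, are the branches.

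This defines a switch graph $G(m)$. It has $4m(2m-1)$ nodes, each of valence three, and the same number of switches.

\begin{theorem}\label{thm:grid}
The depth of $G(m)$ is at least $m/3$.
\end{theorem}

We identify nodes with edges of $\Gamma$. In a state $a$, each edge of $\Gamma$ chooses one of its endpoints. The graph $G(m)_a$ then has an arrow from that edge to the next edge on the circle around the chosen endpoint. Every node has exactly one outgoing arrow. Consequently the directed cycles are disjoint, and each component contains exactly one of them. So $\kappa(a)$ is the number of directed cycles.

Let $I(a)$ be the set of vertices of $\Gamma$ that are chosen by all their incident edges. This set is \emph{independent}, meaning that no two of its elements are adjacent. Each $u\in I(a)$ gives a directed cycle, namely the circle around $u$. We call these cycles \emph{short}, and all other directed cycles \emph{long}.

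Divide $\Gamma$ into $m$ \emph{horizontal strips}, the $i$th consisting of rows $2i-1$ and $2i$. Define $m$ \emph{vertical strips} in the same way. The perimeter of a strip is a cycle in $\Gamma$ through all $4m$ of its vertices.

\begin{lemma}\label{lem:cycles}
Every state satisfies $\,2m^2-|I(a)|\le3\bigl(2m^2-\kappa(a)\bigr)$.
\end{lemma}

\begin{proof}
We first show that a long cycle has at least six nodes. Follow the cycle and record the vertex of $\Gamma$ whose circle it is on. This vertex changes only at a node, and then it moves across the corresponding edge of $\Gamma$. We obtain a nonconstant closed walk in $\Gamma$ with no repeated edge. Its length is even and at least four. If the length is at least six, the claim holds.

Otherwise the walk is the boundary of a unit square. The orientations of the circles alternate around this square. At two opposite corners, the cycle therefore goes around the outside of the corner, and visits all the other edges at that corner. Since $m\ge2$, the valences of two opposite corners have sum at least six. This gives at least two more nodes, and proves the claim.

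Now give each edge of $\Gamma$ a weight, equal to $1/4$ times the number of strip perimeters that contain it. Every edge has weight at least $1/4$. Every vertex lies on exactly two perimeters, so the weights at each vertex sum to $1$. The total weight is thus $2m^2$. A short cycle has weight $1$, and a long cycle has weight at least $3/2$. Since the cycles are disjoint,
\[
|I(a)|+\tfrac32\bigl(\kappa(a)-|I(a)|\bigr)\le2m^2.
\]
This rearranges to the stated inequality.
\end{proof}

The next lemma is a version of the energy barrier for the hard-core model on a grid; compare Nardi, Zocca, and Borst \cite{NZB}.

\begin{lemma}\label{lem:barrier}
Let $I_0,\dots,I_n$ be independent sets in $\Gamma$ with $|I_i\setminus I_{i+1}|\le1$ for all $i$. Suppose $I_0$ is the set of even vertices and $I_n$ is the set of odd vertices. Then $|I_i|\le2m^2-m$ for some $i$.
\end{lemma}

\begin{proof}
An independent set $I$ contains at most $2m$ vertices of a strip, since the perimeter is a cycle of length $4m$. If equality holds, call the strip \emph{full}. In that case $I$ meets the strip in exactly its even vertices or exactly its odd vertices, and we call this the parity of the strip.

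Suppose that $|I_i|>m(2m-1)$ for every $i$. Then each $I_i$ has a full horizontal strip and a full vertical strip.

Let $I$ and $I'$ be independent sets with $|I\setminus I'|\le1$. A horizontal strip that is full for $I$ and a vertical strip that is full for $I'$ have the same parity. Indeed, if they did not, the $2\times2$ block where they meet would contain two elements of $I\setminus I'$.

Taking $I=I'=I_i$ shows that all full strips of $I_i$ have one parity. Taking $I=I_i$ and $I'=I_{i+1}$ shows that this parity does not depend on $i$. But it is even for $I_0$ and odd for $I_n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Consider the state in which every edge chooses its even endpoint, and the state in which every edge chooses its odd endpoint. In both, the short cycles cover all the nodes and $\kappa=2m^2$. So both lie in $Q_j$ for $j=|V|-2m^2$.

Changing one switch removes at most one element from $I(a)$. By Lemma~\ref{lem:barrier}, any path between our two states passes through a state $a$ with $|I(a)|\le2m^2-m$. By Lemma~\ref{lem:cycles}, this state has $\kappa(a)\le2m^2-m/3$, that is, $\rho(a)\ge j+m/3$.
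\end{proof}

\subsection{Long differentials}

\begin{proof}[Proof of Theorem~\ref{thm:summands}]
By Theorem~\ref{thm:grid} and Proposition~\ref{prop:deletion}, we can delete switches from $G(3\ell_i)$ to obtain a graph of depth exactly $\ell_i$. Take the disjoint union of these graphs, and add clasps as in Proposition~\ref{prop:clasp}. The result is a switch graph $G$ whose diagram represents a knot $K$. None of these choices depends on $N$.

By Lemma~\ref{lem:elder} and Propositions~\ref{prop:union} and~\ref{prop:clasp}, the module $P(G)$ has the direct summand $\bigoplus_i\Z[T]/(T^{\ell_i})$. Theorem~\ref{thm:top} then gives the required summand of $H^0(K)$.

To count crossings, let $L=\sum_i\ell_i^2$. Together the graphs $G(3\ell_i)$ have at most $72L$ switches and at most $216L$ node arcs. Deletion increases neither number. The link thus has at most $216L$ components, so we add at most $216L$ clasps. Hence $G$ has at most $288L$ switches, and $D(G)$ has at most $864L$ crossings.
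\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:summands} to the list $1,2,\dots,2k$. By the last assertion of Theorem~\ref{thm:top}, the knot $K$ constructed there has $S/(\omega^\ell)$ as a direct summand of $H^0(K;S)$ for $1\le\ell\le2k$.

In the Bar-Natan case this summand is $\F[t]/(t^\ell)$, so $d_\ell\ne0$ by \eqref{eq:pages}. In the Lee and Gornik cases it is $\F[x]/(x^{(N-1)\ell})$, with $t=x^N$. The powers of $t$ span an $\F[t]$-summand of this module, isomorphic to $\F[t]/(t^j)$ with
\[
j=\lceil (N-1)\ell/N\rceil.
\]
As $\ell$ runs from $1$ to $2k$, the number $j$ starts at $1$, grows in steps of at most $1$, and reaches at least $k$. Hence $d_1,\dots,d_k$ are all nonzero.

Finally, consider the ribbon knot $K\#-K$, where $-K$ is the reversed mirror of $K$. By Lemma~\ref{lem:canonical}, the module $H^*(-K;S)$ contains a nontorsion element. Since $S$ is a principal ideal domain, it has a free summand. By (C5) and the K\"unneth formula, $H^*(K;S)$ is then a direct summand of $H^*(K\#-K;S)$. So the same differentials are nonzero for $K\#-K$.
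\end{proof}

\subsection{The upper bound}

Fix one of the specializations $S$ from Section~\ref{sec:torsion}.

\begin{theorem}\label{thm:upper}
If $K$ has a diagram with $c$ crossings, then $\Ord(K)\le62\sqrt c$.
\end{theorem}

We will use band moves to cut $K$ into a connected sum of smaller knots. Their effect is controlled by the following lemma, whose argument is that of \cite{Sar,JMZ}.

\begin{lemma}\label{lem:bands}
If a knot $K'$ is obtained from a knot $K$ by $b$ band moves, then $\Ord(K)\le\Ord(K')+b$. Also, $\Ord(K_1\#K_2)\le\max\{\Ord(K_1),\Ord(K_2)\}$.
\end{lemma}

\begin{proof}
Each band move is an oriented saddle in a suitable diagram, and we can keep it away from the basepoint. The saddles and their reverses give $S$-linear maps
\[
\phi\colon H^*(K;S)\to H^*(K';S),\qquad \psi\colon H^*(K';S)\to H^*(K;S),
\]
where for each change of diagram we use mutually inverse isomorphisms. Each saddle map intertwines any dot on its target with some dot on its source. Applying (C4) from the middle outward, we find that $\psi\phi$ is a unit times a product of $b$ operators $\delta(x_p,x_q)$. Since $K$ is a knot, each of these acts by $\omega$.

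If $z$ is torsion, then so is $\phi(z)$. Hence $\omega^{\Ord(K')}\phi(z)=0$, and applying $\psi$ gives $\omega^{\Ord(K')+b}z=0$. The second statement follows from (C5) and the K\"unneth formula over $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We induct on $c$. If $c\le2$, then $K$ is the unknot and $\Ord(K)=0$. Otherwise, regard the diagram as a $4$-valent plane graph.

The planar separator theorem of Lipton and Tarjan \cite{LT} says that the vertices of a planar graph with $c$ vertices can be partitioned into sets $U$, $U'$, and $W$ such that no edge joins $U$ to $U'$, and
\[
|U|,|U'|\le2c/3,\qquad |W|\le2\sqrt{2c}.
\]
Move the elements of $W$ one at a time into the smaller of $U$ and $U'$. Since $\lceil c/2\rceil\le2c/3$, both sets still have size at most $2c/3$. At most $4|W|$ edges now join them.

Take a regular neighborhood of the subgraph spanned by $U$. Its boundary is a union of circles that meets the diagram in at most $4|W|$ points. On each circle the signs of the intersections sum to zero. If there are any intersections, then two consecutive ones have opposite signs, and an oriented saddle along the circle removes them both. After $b\le2|W|$ saddles, the diagram misses all the circles. It now represents a link with at most $b+1$ components. Each component has all its crossings in $U$ or all in $U'$.

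As long as two different components cross, take the oriented smoothing of one such crossing. This is a band move that merges them. We end with a split union of knots $K_1,\dots,K_n$, each having a diagram with at most $2c/3$ crossings. Further bands turn this union into $K_1\#\cdots\#K_n$. Every move in this paragraph lowers the number of components, so there are at most $b$ of them.

We have used at most $2b\le8\sqrt{2c}$ bands in total. By Lemma~\ref{lem:bands} and induction,
\[
\Ord(K)\le62\sqrt{2c/3}+8\sqrt{2c}\le62\sqrt c\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The upper bound follows from Theorem~\ref{thm:upper} and \eqref{eq:ord}. For the lower bound, let $\ell=2\lfloor\sqrt c/60\rfloor$, which we may assume is positive. The knot constructed in Theorem~\ref{thm:summands} for the single integer $\ell$ has at most $900\ell^2\le c$ crossings. Its homology over $S$ contains $S/(\omega^\ell)$, so $\Ord(K)\ge\ell$. By \eqref{eq:ord}, $\lambda(K)\ge\ell/2$.
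\end{proof}

\appendix

\section{Homological Algebra}\label{sec:algebra}

Here we prove the two algebraic facts used above. Both are well known.

\begin{lemma}\label{lem:pages}
Let $C$ be a bounded complex of finitely generated free graded $\F[t]$-modules, where $\F$ is a field and $\deg t>0$. For $k\ge1$, the differential $d_k$ in the spectral sequence of the filtered complex $C/(t-1)$ is nonzero if and only if $\F[t]/(t^k)$ is a direct summand of $H^*(C)$.
\end{lemma}

\begin{proof}
By the graded Smith normal form, $C$ is a direct sum of shifted copies of $\F[t]$ and of the complexes $\F[t]\xrightarrow{t^j}\F[t]$ with $j\ge0$. The spectral sequence splits accordingly. A summand of the first kind has no differentials. A summand of the second kind has homology $\F[t]/(t^j)$, and its only nonzero differential is $d_j$.
\end{proof}

The second fact is the elder rule from persistent homology \cite{EH}. We include a proof because we need it over $\Z$.

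\begin{lemma}\label{lem:elder}
For every switch graph $G$, there are positive integers $n_1,\dots,n_s$ with
\[
P(G)\cong\Z[T]\oplus\bigoplus_{i=1}^s\Z[T]/(T^{n_i}).
\]
The depth of $G$ is the largest $n_i$, or $0$ if $s=0$.
\end{lemma}

\begin{proof}
Grade $P(G)$ by $\deg T=1$ and $\deg[a]=\rho(a)$. In degree $j$, there is a generator $T^{j-\rho(a)}[a]$ for each vertex $a$ of $Q_j$, and each edge of $Q_j$ identifies two generators. So the degree $j$ part of $P(G)$ is the free abelian group on the components of $Q_j$. Multiplication by $T$ is induced by the inclusion $Q_j\subset Q_{j+1}$.

Order the states so that $\rho$ is nondecreasing, and let $a_0$ be the first. For $a\ne a_0$, let $j(a)\ge\rho(a)$ be least such that $a$ is joined to an earlier state in $Q_{j(a)}$. Choose such an earlier state $a^-$, and set
\[
y_a=[a]-T^{\rho(a)-\rho(a^-)}[a^-].
\]
The elements $[a_0]$ and $y_a$ generate $P(G)$, and $T^{j(a)-\rho(a)}y_a=0$. This gives a graded surjection
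\[
\Z[T]\oplus\bigoplus_{a\ne a_0}\Z[T]/(T^{j(a)-\rho(a)})\longrightarrow P(G).
\]
In degree $j$, the left side is free abelian, with one generator for each state that comes first in its component of $Q_j$. The two sides have the same finite rank in every degree, so the surjection is an isomorphism.

Since $Q$ is connected, the torsion in degree $j$ is spanned by the differences of components of $Q_j$. It is annihilated by $T^\ell$ exactly when all these components merge in $Q_{j+\ell}$. This proves the statement about depth.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ada} C.~Adams, \emph{Triple crossing number of knots and links}, J. Knot Theory Ramifications \textbf{22} (2013).

\bibitem{Ali} A.~Alishahi, \emph{Unknotting number and Khovanov homology}, Pacific J. Math. \textbf{301} (2019).

\bibitem{AD} A.~Alishahi and N.~Dowlin, \emph{The Lee spectral sequence, unknotting number, and the knight move conjecture}, Topology Appl. \textbf{254} (2019).

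\bibitem{AF} M.~Asaeda and C.~Frohman, \emph{A note on the Bar-Natan skein module}, Internat. J. Math. \textbf{18} (2007).

\bibitem{BN02} D.~Bar-Natan, \emph{On Khovanov's categorification of the Jones polynomial}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem{BN05} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. \textbf{9} (2005).

\bibitem{BN07} D.~Bar-Natan, \emph{Fast Khovanov homology computations}, J. Knot Theory Ramifications \textbf{16} (2007).

\bibitem{EH} H.~Edelsbrunner and J.~Harer, \emph{Computational Topology: An Introduction}, Amer. Math. Soc., 2010.

\bibitem{Gor} B.~Gornik, \emph{Note on Khovanov link cohomology}, arXiv:math/0402266.

\bibitem{ILM} D.~Iltgen, L.~Lewark, and L.~Marino, \emph{Khovanov homology and rational unknotting}, arXiv:2110.15107.

\bibitem{JMZ} A.~Juh\'asz, M.~Miller, and I.~Zemke, \emph{Knot cobordisms, bridge index, and torsion in Floer homology}, J. Topol. \textbf{13} (2020).

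\bibitem{Kho} M.~Khovanov, \emph{Link homology and Frobenius extensions}, Fund. Math. \textbf{190} (2006).

\bibitem{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. \textbf{199} (2008).

\bibitem{Kra} D.~Krasner, \emph{Equivariant $sl(n)$-link homology}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. \textbf{197} (2005).

\bibitem{Lew} L.~Lewark, \emph{Rasmussen's spectral sequences and the $\slN$-concordance invariants}, Adv. Math. \textbf{260} (2014).

\bibitem{LL} L.~Lewark and A.~Lobb, \emph{New quantum obstructions to sliceness}, Proc. Lond. Math. Soc. \textbf{112} (2016).

\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. \textbf{36} (1979).

\bibitem{MM} C.~Manolescu and M.~Marengon, \emph{The Knight Move Conjecture is false}, Proc. Amer. Math. Soc. \textbf{148} (2020).

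\bibitem{NZB} F.~R.~Nardi, A.~Zocca, and S.~C.~Borst, \emph{Hitting time asymptotics for hard-core interactions on grids}, J. Stat. Phys. \textbf{162} (2016).

\bibitem{Ras} J.~Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. \textbf{182} (2010).

\bibitem{Roz} L.~Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem{Sar} S.~Sarkar, \emph{Ribbon distance and Khovanov homology}, Algebr. Geom. Topol. \textbf{20} (2020).

\bibitem{TW} S.~Tripp and Z.~Winkeler, \emph{On the invariance of the Dowlin spectral sequence}, arXiv:2207.14415.

\bibitem{Tur} P.~Turner, \emph{Calculating Bar-Natan's characteristic two Khovanov homology}, J. Knot Theory Ramifications \textbf{15} (2006).

\end{thebibliography}

\end{document}
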